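\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\bE}{\mathbf E}
\newcommand{\vv}{\underline v}

\begin{document}
\title[Ricci positive metrics on manifolds of Fano type]{On the existence of Ricci positive metrics\\ on manifolds of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

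Yau's solution of the Calabi conjecture \cite{Y} has a well-known Riemannian consequence: {\it every Fano manifold carries a metric of positive Ricci curvature}. This metric is K\"ahler, and no other compact complex manifold has a K\"ahler metric of positive Ricci curvature. If $-K_X$ is only nef and big, then it is semi-ample, and Yau's theorem gives a metric whose Ricci curvature is non-negative and somewhere positive. The deformations of Aubin \cite{Au} and Ehrlich \cite{Eh} then make it positive everywhere.

Birational geometry leads to a much larger class of manifolds.

\begin{defi}
A projective manifold $X$ is of Fano type if there is an effective $\mathbb Q$-divisor $D=\sum c_iD_i$ such that $-(K_X+D)$ is ample and $(X,D)$ is klt. The last condition means that $\prod |f_i|^{-2c_i}$ is locally integrable, where $f_i$ is a local equation of $D_i$.
\end{defi}

The support of $D$ may be singular. Unlike Fano manifolds, manifolds of Fano type do not form a bounded family. For example, take a smooth hyperplane section $H$ of a smooth cubic threefold, and let $X$ be the blow-up of the cubic along a smooth curve cut out on $H$ by a hypersurface of degree $d$. If $E$ is the exceptional divisor and $\tilde H$ is the strict transform of $H$, then
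$$-(K_X+(1-\epsilon)\tilde H)\,=\,(1+\epsilon)H-\epsilon E$$
is ample for small $\epsilon>0$. So $X$ is of Fano type. But $-K_X$ is negative on $\tilde H$ for $d\ge3$, and $b_3(X)\to\infty$ as $d\to\infty$.

This raises the question of whether every manifold of Fano type has a Riemannian metric of positive Ricci curvature. Surfaces of Fano type are rational, so for them the answer is contained in \cite{SY}. In higher dimensions, the constructions that we know beyond Yau's theorem use group actions, bundle structures or surgery (see for instance \cite{BM,Re}), and they do not apply to a general manifold of Fano type. Complex geometry does provide a {\it singular} metric of positive Ricci curvature, in the following sense. Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$.

\begin{defi}\label{def:sing}
Let $\omega=\omega_0+\ddb\varphi$, where $\varphi$ is a bounded $\omega_0$-psh function, and let $\lambda\in\RR$. We call $\omega$ a singular K\"ahler metric with $\Ric(\omega)\ge\lambda\omega$ if, for some quasi-psh function $\psi$,
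\begin{equation}\label{eq:sing}
\omega^n=e^{-\lambda\varphi-\psi}\,\omega_0^n,\qquad \Ric(\omega_0)-\lambda\omega_0+\ddb\psi\ \ge\ 0 .
\end{equation}
\end{defi}

The positive current in \eqref{eq:sing} is $\Ric(\omega)-\lambda\omega$. For a conic K\"ahler--Einstein metric it equals $2\pi[D]$. In general its singularities can be dense.

By a {\it regularization} of $\omega$ we mean a sequence of smooth K\"ahler metrics $\omega_j\in[\omega_0]$, with Ricci curvature bounded below by some fixed constant, such that $\omega_j^n/\omega_0^n\to\omega^n/\omega_0^n$ in $L^p$ for some $p>1$. Guo, Song and Sturm \cite[Corollary 1.1]{GSS} proved the following stability theorem. Among K\"ahler metrics in $[\omega_0]$ with a given lower Ricci bound and a given $L^p$ bound on the volume density, two metrics with $L^1$-close volume forms have uniformly close distance functions. Thus the distance functions of a regularization converge uniformly to a limit $d_\omega$ which depends only on $\omega$. For conic K\"ahler--Einstein metrics along simple normal crossing divisors, $(X,d_\omega)$ is the usual metric completion (see \cite{Da,TW}).

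We are led to a second question: can $(X,d_\omega)$ be approximated by smooth metrics {\it without losing the constant $\lambda$}? For conic metrics along a smooth pluri-anticanonical divisor this was done in \cite{CDS,Ti15}, and the semi-ample case is in \cite{Sh}. For divisors with no positivity, Datar \cite{Da} and Tian--Wang \cite{TW} obtained K\"ahler approximations with a worse lower bound, and \cite{GSS} does so for currents. The loss is unavoidable in the K\"ahler category. If $\omega_j\in[\omega]$ and $\Ric(\omega_j)\ge(\lambda-o(1))\omega_j$, then $2\pi c_1(X)-\lambda[\omega]$ is nef, and this fails for all $\lambda\ge0$ in the example above when $d\geq 3$. The sharp constant has been recovered in the synthetic sense of RCD spaces, in \cite{dBS} for conic metrics and in \cite{GSS} for currents. Synthetic bounds, however, do not produce smooth metrics.

We answer both questions.

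\begin{theo}\label{main1}
Every projective manifold of Fano type admits a smooth Riemannian metric of positive Ricci curvature. The metric can be chosen conformal to a K\"ahler metric in any given K\"ahler class.
\end{theo}

\begin{theo}\label{main2}
Let $\omega$ be a singular K\"ahler metric with $\Ric(\omega)\ge\lambda\omega$ on a compact K\"ahler manifold $X$. Then there are a regularization $\omega_j$ of $\omega$, with Riemannian metrics $g_j$, and smooth functions $u_j$ tending uniformly to $0$, such that $\tilde g_j=e^{2u_j}g_j$ satisfies
$$\Ric(\tilde g_j)\ \ge\ \Big(\lambda-\frac1j\Big)\,\tilde g_j .$$
If $\lambda\ne0$, we can arrange that $\Ric(\tilde g_j)\ge\lambda\tilde g_j$. The distance functions of $\tilde g_j$ converge uniformly to $d_\omega$.
\end{theo}

The stability theorem of \cite{GSS} is used only for the last sentence of Theorem \ref{main2}.

Our starting point is the smoothing method of \cite{TW}. One replaces the singular factor $|S|^2$ in the Monge--Amp\`ere equation by a positive function depending on a parameter $\delta$. The new equation is solved variationally, because its Ding functional dominates the old one. The solutions have a uniform, non-sharp Ricci lower bound, so Cheeger--Colding theory applies to them. In Section 2 we carry this out for arbitrary currents, using Demailly's approximation \cite{De}. In Section 3 we prove an $\epsilon$-regularity theorem for these smoothings, and deduce that the constant $\lambda$ is lost only where the harmonic radius $\rho$ is very small.

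The main new step is in Section 4. On any non-collapsed manifold with a lower Ricci bound and $\epsilon$-regularity, we construct a uniformly bounded function $w$ with
$$(m-2)\nabla^2w+(\Delta w)\,g\ \ge\ \Big(\frac1{2\rho}-C\Big)g ,$$
where $m$ is the real dimension. No description of the singularities is needed. In Section 5 we use a small multiple of $w$ to change the metric conformally. This restores the lost curvature and proves both theorems.

\section{Smoothing singular K\"ahler metrics}

In this section and the next, $\omega,\varphi,\psi,\lambda$ are as in Definition \ref{def:sing}. Put $V=\int_X\omega_0^n$ and $F=\omega^n/\omega_0^n$. Since $e^{-\psi}$ is integrable, the openness theorem \cite{Bo2} gives $F\in L^{p_1}$ for some $p_1>1$. We fix $p\in(1,p_1)$.

We call $S:X\to[0,\infty)$ a {\it norm function} if $S\not\equiv0$ and locally
$$S=\sum_{i,k=1}^l h_{i\bar k}\,f_i\,\overline{f_k},$$
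where the $f_i$ are holomorphic and $(h_{i\bar k})$ is a smooth positive definite Hermitian matrix.

\begin{theo}\label{smoothing}
There is a constant $C_0=C_0(X,\omega_0,\omega,\lambda,p)$ with the following property. Let $\epsilon\in(0,1)$, with $\epsilon<\lambda$ if $\lambda>0$, and put $s=\lambda-\epsilon$. Then there are a positive integer $N$, a norm function $S$ and $\delta_0\in(0,1)$ such that for all $\delta\in(0,\delta_0]$ the equation
\begin{equation}\label{eq:app}
(\omega_0+\ddb\varphi_\delta)^n\,=\,e^{-s\varphi_\delta}\,(S+\delta)^{-1/N}\,\omega_0^n
\end{equation}
has a smooth solution, and $\omega_\delta=\omega_0+\ddb\varphi_\delta$ satisfies:

\smallskip\noindent
i) $\|\omega_\delta^n/\omega_0^n-F\|_{L^p}\le\epsilon$;

\smallskip\noindent
ii) $\omega_0\le C_0\,\omega_\delta$, and every unit ball of $\omega_\delta$ has volume at least $C_0^{-1}$;

\smallskip\noindent
iii) $\displaystyle \Ric(\omega_\delta)\ge\Big(\lambda-C_0\,\epsilon-C_0\,\frac{\delta}{S+\delta}\Big)\omega_\delta$.
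\end{theo}

Note that $s\neq0$. Put $\alpha=\Ric(\omega_0)-s\omega_0$ and $\psi'=\psi+\epsilon\varphi$. Then \eqref{eq:sing} gives
$$\omega^n=e^{-s\varphi-\psi'}\omega_0^n,\qquad \alpha+\ddb\psi'\ge0 .$$
The first lemma is Demailly's approximation theorem \cite{De}. We recall the construction because we need the precise form of the approximants.

\begin{lem}\label{demailly}
There are norm functions $S_N$ and a constant $C$ independent of $N$ such that $\psi_N=\frac1N\log S_N$ satisfies $\psi'\le\psi_N\le C$, converges pointwise to $\psi'$, and
$$\alpha+\ddb\psi_N\ \ge\ -\frac CN\,\omega_0\quad\text{on }\{S_N>0\}.$$
\end{lem}

\begin{proof}
Choose finitely many triples of concentric coordinate balls $U_a\Subset U_a'\Subset U_a''$ such that the $U_a$ cover $X$, and write $\alpha=\ddb\phi_a$ near $\overline{U_a''}$. Let $(f_{a,i})_{i\ge1}$ be an orthonormal basis of the holomorphic functions in $L^2(U_a'',e^{-N(\psi'+\phi_a)}\omega_0^n)$, and put
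$$K_a=e^{-N\phi_a}\sum_i|f_{a,i}|^2 .$$
The Ohsawa--Takegoshi theorem gives $K_a\ge C^{-1}e^{N\psi'}$. Together with the mean value inequality, this shows that on $U_a$ the functions $\frac1N\log K_a$ are uniformly bounded above and converge pointwise to $\psi'$. By H\"ormander's estimate, for $x\in U_a$ the number $K_a(x)$ is comparable, uniformly in $N$, to the same quantity formed on a ball of small fixed radius about $x$. The latter does not depend on the choice of the potential of $\alpha$. Hence $K_a\le CK_b$ on $U_a\cap U_b$.

Next we truncate the sums. For fixed $N$ and $a$, finitely many functions $f_{a,1},\dots,f_{a,l_0}$ generate the multiplier ideal $\mathcal J(N\psi')$ on $U'_a$. By Cartan's Theorem B and the open mapping theorem, every $f$ in our Hilbert space satisfies
$$|f|^2\le C_N\sup_{U_a'}|f|^2\sum_{i\le l_0}|f_{a,i}|^2\quad\text{on }U_a .$$
Unit vectors orthogonal to $f_{a,1},\dots,f_{a,l}$ tend to $0$ uniformly on $U_a'$ as $l\to\infty$. So for large $l\geq l_0$, the function $k_a=e^{-N\phi_a}\sum_{i\le l}|f_{a,i}|^2$ satisfies $k_a\ge K_a/2$ on $U_a$.

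Choose $\vartheta_a\in C_0^\infty(U_a)$ with $\sum\vartheta_a^2=1$, and put $S_N=A\sum_a\vartheta_a^2k_a$, where the constant $A$ is independent of $N$ and so large that $\psi_N\ge\psi'$. Near a point where $\vartheta_a\neq0$, all the functions $f_{b,i}$ which occur are holomorphic combinations of $f_{a,1},\dots,f_{a,l}$. Thus $S_N$ is a norm function. Finally, $\ddb\log k_a\ge-N\alpha$, and the function $\log\sum e^{t_a}$ is convex, so
$$\ddb\log S_N\ \ge\ -N\alpha+2A\sum_a\frac{k_a}{S_N}\big(\vartheta_a\ddb\vartheta_a-\sqrt{-1}\,\partial\vartheta_a\wedge\bar\partial\vartheta_a\big).$$
Since $k_a\le CS_N$ on $U_a$, the last sum is at least $-C\omega_0$.
\end{proof}

To solve \eqref{eq:app} when $s>0$, we use the variational method, as in \cite[Section 2]{TW}. Let $\bE$ be the Monge--Amp\`ere energy on the finite energy space $\mathcal E^1(X,\omega_0)$. It is the primitive of $\phi\mapsto V^{-1}(\omega_0+\ddb\phi)^n$, and we normalize it by $\bE(\varphi)=0$. We need two standard facts (\cite{Be,BBEGZ,BBGZ}, together with \cite{Ko}).

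\smallskip\noindent
(V1) The sets $\{\sup\phi=0,\ \bE(\phi)\ge-C\}$ are compact in $L^1$. On them $\bE$ is upper semi-continuous, and $\phi\mapsto e^{-\phi}$ is continuous into every $L^r$, $r<\infty$.

\smallskip\noindent
(V2) Let $t>0$, and let $f>0$ belong to $L^r$ for some $r>1$. Suppose that the functional $-\bE(\phi)-\frac1t\log\int_X e^{-t\phi}f\,\omega_0^n$ is coercive, that is, bounded below by $c(\sup\phi-\bE(\phi))-C$ with $c>0$. Then it has a minimizer. The minimizer is bounded and, after adding a constant, solves $(\omega_0+\ddb\phi)^n=e^{-t\phi}f\,\omega_0^n$.

\smallskip
If $f$ is smooth and positive, the solution in (V2) is smooth by \cite{ST}. Now put $\nu=\omega^n/V$ and
$$J(\phi)=\int_X(\phi-\varphi)\,d\nu-\bE(\phi),\qquad \cD_t(\phi)=-\bE(\phi)-\frac1t\log\int_Xe^{-t(\phi-\varphi)}\,d\nu .$$
This $J$ is Aubin's functional based at $\varphi$. It is non-negative and lower semi-continuous, and it vanishes only if $\phi-\varphi$ is constant. It differs from $\sup\phi-\bE(\phi)$ by a bounded amount.

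\begin{lem}\label{coercive}
If $0<s<\lambda$, then $\cD_s\ge\big(1-(s/\lambda)^{1/n}\big)J$.
\end{lem}

\begin{proof}
By monotone approximation it is enough to consider bounded $\phi$. We first show that $\cD_\lambda(\phi)\ge0$. Let $\varphi_t$, $t\in[0,1]$, be the bounded weak geodesic from $\varphi$ to $\phi$. It satisfies $|\varphi_t-\varphi_{t'}|\le C|t-t'|$, and $\bE(\varphi_t)$ is affine. On the product of $X$ with a strip, the function $\Psi=\lambda\varphi_t+\psi$ satisfies $\Ric(\omega_0)+\ddb\Psi\ge0$. Therefore $-\log\int_Xe^{-\Psi}\omega_0^n$ is convex in $t$. This is Berndtsson's theorem \cite{Bo1}. For singular weights on K\"ahler manifolds, it is the plurisubharmonic variation of the fiberwise Bergman kernel of $K_X+L$ proved in \cite{Cao,ZZ}, applied to $L=-K_X$. So $\cD_\lambda(\varphi_t)$ is convex, and it vanishes at $t=0$. Moreover,
$$\cD_\lambda(\varphi_t)=J(\varphi_t)+O(t^2)\ \ge\ -O(t^2).$$
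Hence $\cD_\lambda(\phi)\ge0$.

Next put $\tau=s/\lambda$ and $\phi^\tau=\varphi+\tau(\phi-\varphi)$. From the definitions,
$$\cD_s(\phi)=\tau^{-1}\cD_\lambda(\phi^\tau)+J(\phi)-\tau^{-1}J(\phi^\tau).$$
We conclude by Ding's inequality $J(\phi^\tau)\le\tau^{1+1/n}J(\phi)$ (see \cite{Di,BBGZ}).
\end{proof}

\begin{lem}\label{solve}
Let $\chi_k$ be smooth functions with $\psi'\le\chi_k\le C$ and $\chi_k\to\psi'$ almost everywhere. Then there are smooth solutions of
$$(\omega_0+\ddb\varphi_k)^n=e^{-s\varphi_k-\chi_k}\,\omega_0^n$$
such that $e^{-s\varphi_k-\chi_k}\to F$ in $L^p$.
\end{lem}

\begin{proof}
By dominated convergence, $e^{-\chi_k}\to e^{-\psi'}$ in $L^{p_1}$. The measures $\nu_k=V^{-1}e^{-s\varphi-\chi_k}\omega_0^n$ satisfy $c\,\omega_0^n\le\nu_k\le\nu$ and $\nu_k(X)\to1$.

Suppose that $s<0$. Then $\varphi_k$ exists by the Aubin--Yau theorem. Since $\varphi$ is a subsolution, the comparison principle gives $\varphi_k\ge\varphi$. Integrating the equation, we find
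$$\int_X\big(e^{|s|(\varphi_k-\varphi)}-1\big)\,d\nu_k=1-\nu_k(X)\to0 .$$
So $\varphi_k\to\varphi$ in $L^1$. In particular, the $\varphi_k$ are also uniformly bounded above, and the assertion follows.

Suppose that $s>0$. Define $\cD^k$ like $\cD_s$, with $\nu_k$ in place of $\nu$. Since $\nu_k\le\nu$, Lemma \ref{coercive} gives $\cD^k\ge\cD_s\ge cJ$. By (V2), $\cD^k$ has a smooth minimizer $\phi_k$, which we normalize by $\sup\phi_k=0$. Then
$$cJ(\phi_k)\le\cD^k(\phi_k)\le\cD^k(\varphi)=-\frac1s\log\nu_k(X)\to0 .$$
By (V1), $\phi_k\to\varphi-\sup\varphi$ in $L^1$, and the functions $e^{-s\phi_k}$ converge in every $L^r$. The solution $\varphi_k=\phi_k+\mathrm{const}$ has volume density $Ve^{-s\phi_k-\chi_k}/\int_Xe^{-s\phi_k-\chi_k}\omega_0^n$. By H\"older's inequality, this converges to $F$ in $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smoothing}]
For $0<\delta\le e^{-N^2}$, the smooth function $\chi_{N,\delta}=\frac1N\log(S_N+\delta)$ lies between $\psi_N$ and $\max(\psi_N,-N)+\frac1N\log2$. So Lemma \ref{solve} applies to every sequence of such functions with $N\to\infty$. Consequently, for all large $N$ and all $\delta\le\delta_0=e^{-N^2}$, equation \eqref{eq:app} with $S=S_N$ has a solution satisfying i). We fix such an $N$, so large that $\alpha+\ddb\psi_N\ge-\epsilon\omega_0$ on $\{S>0\}$.

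Differentiating \eqref{eq:app} gives
\begin{equation}\label{eq:ric}
\Ric(\omega_\delta)=s\,\omega_\delta+\alpha+\frac1N\,\ddb\log(S+\delta).
\end{equation}
Since $\log(e^t+\delta)$ is convex in $t$, we have $\ddb\log(S+\delta)\ge\frac S{S+\delta}\ddb\log S$ on the dense set $\{S>0\}$. Therefore, on all of $X$,
\begin{equation}\label{eq:ric2}
\Ric(\omega_\delta)\ \ge\ s\,\omega_\delta-\epsilon\,\omega_0+\frac\delta{S+\delta}\,\alpha .
\end{equation}
In the rest of this proof, constants do not depend on $\epsilon,N,\delta$. By i) and \cite{Ko}, $\operatorname{osc}\varphi_\delta\le C$. By \eqref{eq:ric2} and the Chern--Lu inequality \cite[Proposition 7.1]{JMR}, for a large constant $B$,
$$\Delta_{\omega_\delta}\big(\log\tr_{\omega_\delta}\omega_0-B\varphi_\delta\big)\ \ge\ \tr_{\omega_\delta}\omega_0-C .$$
The maximum principle yields $\omega_0\le C\omega_\delta$, and then iii) follows from \eqref{eq:ric2}. In a fixed K\"ahler class, an $L^p$ bound on the volume density bounds the diameter \cite[Theorem 4.1]{Li}. The total volume is fixed, so volume comparison gives the rest of ii).
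\end{proof}

\section{Basic estimates for the smoothed metrics}

Let $(M^m,g)$ be a closed Riemannian manifold. We define the harmonic radius $\rho(x)$ as the supremum of all $r\in(0,1]$ such that $B_r(x)$ carries harmonic coordinates in which
$$\tfrac12\delta_{ab}\le g_{ab}\le2\delta_{ab},\qquad r\sup|\partial g_{ab}|+r^{3/2}[\partial g_{ab}]_{1/2}\le1 .$$
The function $\rho$ is positive and $1$-Lipschitz. We write $V_m$ for the volume of the unit ball in $\RR^m$. We will use Anderson's theorem \cite{An} in the following form. There is $c=c(m)>0$ such that if $r\le1$, $|\Ric|\le cr^{-2}$ on $B_r(x)$ and $\vol B_r(x)\ge(1-c)V_mr^m$, then $\rho(x)\ge cr$.

In this section $\epsilon,N,S$ are fixed as in Theorem \ref{smoothing}, and $m=2n$. Constants may depend on these data, but never on $\delta$. The Ricci curvature of $\omega_\delta$ need not be bounded above as $\delta\to0$. However, it is comparable to the energy density of a holomorphic map, and this gives $\epsilon$-regularity.

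\begin{lem}\label{epsreg}
There is $\kappa>0$ such that for every $\delta\le\delta_0$, if $r\le\kappa$ and $\vol B_r(x)\ge(1-\kappa)V_mr^m$ with respect to $\omega_\delta$, then
$$\rho(x)\ge\kappa r\qquad\text{and}\qquad|\Ric(\omega_\delta)|(x)\le(\kappa r)^{-2}.$$
\end{lem}

\begin{proof}
Cover $X$ by finitely many open sets $U$ such that $S=\sum h_{i\bar k}f_i\overline{f_k}$ near $\overline U$. Consider the holomorphic map
$$\iota=[\sqrt\delta:f_1:\dots:f_l]:\ U\to\mathbb{CP}^l .$$
The form $\ddb\log(S+\delta)$ is the pull-back under $(\mathrm{id},\iota)$ of
$$\ddb\log\Big(|\zeta_0|^2+\sum h_{i\bar k}(z)\,\zeta_i\overline{\zeta_k}\Big).$$
This is a smooth form on $\overline U\times\mathbb{CP}^l$, independent of $\delta$ and positive along $\mathbb{CP}^l$. Using \eqref{eq:ric} and $\omega_0\le C_0\omega_\delta$, we obtain on $U$
\begin{equation}\label{eq:map}
C^{-1}\iota^*\omega_{FS}-C\omega_\delta\ \le\ \Ric(\omega_\delta)\ \le\ C\,\iota^*\omega_{FS}+C\omega_\delta .
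\end{equation}

Suppose that the lemma fails for $\kappa_j\to0$, with metrics $\omega_{\delta_j}$ and balls $B_{r_j}(x_j)$. By \cite{Co} and volume comparison, the ratios $\vol B_t(y)/V_mt^m$ tend to $1$ uniformly for $d(x_j,y)\le r_j/2$ and $t\le r_j/4$. Let
$$Q_j=\max_{d(x_j,y)\le r_j/2}\ \big(r_j/2-d(x_j,y)\big)^2\,|\Ric|(y)$$
be attained at $y_j$. If $Q_j$ were bounded along a subsequence, Anderson's theorem would give both conclusions for large $j$. So $Q_j\to\infty$.

Put $\ell_j=|\Ric|(y_j)^{-1/2}\to0$ and multiply the metrics by $\ell_j^{-2}$. Now $|\Ric|(y_j)=1$, and $|\Ric|\le4$ on balls about $y_j$ whose radii tend to infinity. By \cite{An,Co}, the rescaled metrics converge in $C^1$ to flat $\RR^m$. Hence their scalar curvatures tend to $0$ as distributions. Since $\omega_0\le C_0\omega_{\delta_j}$, the rescaled ball $B_2(y_j)$ lies in one of the sets $U$. There the trace of the left inequality in \eqref{eq:map} gives
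$$|d\iota|\le C,\qquad\int_{B_1(y_j)}|d\iota|^2\to0 .$$
So $\iota$ maps a ball of fixed radius about $y_j$ into the unit ball of an affine chart centered at $\iota(y_j)$. Its components are holomorphic, hence harmonic, and the interior gradient estimate gives $|d\iota|(y_j)\to0$. The right inequality in \eqref{eq:map}, with the left one, now gives $|\Ric|(y_j)\to0$. This is a contradiction.
\end{proof}

The next lemma locates the set where the last term in Theorem \ref{smoothing} iii) matters.

\begin{lem}\label{thick}
For every $\tau>0$ there is $c_\tau>0$, independent of $\delta$, such that $S+\delta\ge c_\tau$ wherever the harmonic radius of $\omega_\delta$ is at least $\tau$.
\end{lem}

\begin{proof}
Let $\rho(x)\ge\tau$. There is $r=r(\tau,\kappa)\le\kappa$ such that all balls of radius $r$ centered in $B_{\tau/2}(x)$ satisfy the hypothesis of Lemma \ref{epsreg}. So $|\Ric|\le C_\tau$ on $B_{\tau/2}(x)$. By \eqref{eq:ric}, the non-negative function
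$$v=\log(\sup S+1)-\log(S+\delta)$$
satisfies $|\Delta v|\le C_\tau$ there. The ball $B_{\tau/4}(x)$ has a definite volume with respect to $\omega_\delta$. By the $L^p$ bound on the density, it also has a definite volume with respect to $\omega_0$. Since $\{S=0\}$ has measure zero, the ball contains a point where $S\ge C_\tau^{-1}$. The Harnack inequality now gives $v(x)\le C_\tau$.
\end{proof}

\section{Compactness and the barrier estimate}

This section is purely Riemannian. For $m\ge2$ and $\kappa\in(0,1)$, let $\cM(m,\kappa)$ be the class of closed connected manifolds $(M^m,g)$ such that:

\smallskip\noindent
a) $\Ric(g)\ge-\kappa^{-1}g$;

\smallskip\noindent
b) $\vol B_1(x)\ge\kappa$ for all $x$;

\smallskip\noindent
c) if $r\le\kappa$ and $\vol B_r(x)\ge(1-\kappa)V_mr^m$, then $\rho(x)\ge\kappa r$.

\smallskip
For a symmetric $2$-tensor $A$, put
$$P(A)=(m-2)A+(\tr A)\,g,\qquad\cF(A)=\text{the least eigenvalue of }P(A).$$
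The function $\cF$ is monotone and positively homogeneous, and $\cF(A+B)\ge\cF(A)+\cF(B)$. Our goal is the following estimate.

\begin{theo}\label{barrier}
There is $L=L(m,\kappa)$ such that every $(M,g)\in\cM(m,\kappa)$ carries a smooth function $w$ with
$$-L\le w\le0,\qquad\cF(\nabla^2w)\ \ge\ \frac1{2\rho}-L .$$
\end{theo}

The operator $\cF$ is the principal part of the equation for the least Ricci eigenvalue in a conformal class (cf. \cite{GW}). It is uniformly elliptic but not in divergence form. The Alexandrov--Bakelman--Pucci estimates for such operators in \cite{Cab,WZ} need more than a lower Ricci bound, so we cannot use them. We argue instead by induction on the volume ratio, using the fact that most scales are nearly conical. The way of counting the remaining scales comes from Cheeger and Naber \cite{CN}.

Let $\Theta(x,r)\in(0,1]$ be the volume of $B_r(x)$ divided by the volume of the $r$-ball in the hyperbolic space with $\Ric=-\kappa^{-1}$. It is non-increasing in $r$.

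We first collect what we need about blow-up limits. Let $(M_j,g_j)\in\cM(m,\kappa)$, $x_j\in M_j$ and $r_j\to0$. After passing to a subsequence, $(M_j,r_j^{-2}g_j,x_j)$ converges in the pointed Gromov--Hausdorff topology to a space $(Y,o)$. The $1$-Lipschitz functions $\rho_j=\rho/r_j$ converge to $\rho_\infty:Y\to[0,\infty]$, and the volumes of balls converge \cite{Co,CC1}. For $z\in Y$, the ratio $\mathcal H^m(B_t(z))/V_mt^m$ is non-increasing in $t$. We denote its limit as $t\to0$ by $\Theta(z)$.

\smallskip\noindent
(L1) By c), the regular set of $Y$ is the open set $\cR=\{\rho_\infty>0\}$. It is a $C^{1,1/2}$ Riemannian manifold. There are $C^2$ embeddings $\Phi_j$ of an exhaustion of $\cR$ into $M_j$, compatible with the Gromov--Hausdorff convergence, under which the rescaled metrics converge in $C^1_{loc}$. For given $R,\tau>0$ and large $j$, their images contain $B_R(x_j)\cap\{\rho_j\ge\tau\}$.

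\smallskip\noindent
(L2) The closed set $Y\setminus\cR$ has Hausdorff dimension at most $m-2$ \cite{CC1}. Every point of $\cR$ is joined to almost every other point by a minimal geodesic in $\cR$ \cite[Theorem 3.7]{CC2}. Hence the intersection of $\cR$ with any ball is connected and dense in that ball.

\smallskip\noindent
(L3) If the volume ratio at $z$ is constant in $t$, then $Y$ is a metric cone with vertex $z$ \cite{CC0}. Suppose that $Y$ is a cone with vertex $o$, and write $Y=\RR^k\times C$ with $k$ maximal. We call $\RR^k\times\{\text{vertex}\}$ the {\it spine}. Then $\Theta(z)>\Theta(o)$ off the spine. Otherwise the volume ratio at $z$ would be constant, $z$ would be another vertex, and $Y$ would split off one more line.

\smallskip\noindent
(L4) On such a cone, let $\xi=(\xi_1,\dots,\xi_k)$ be the Euclidean coordinates and let $h$ be the distance to the spine. On $\cR$ we have $\Delta\xi_i=0$ and $\Delta h^2=2(m-k)$, so these functions are $C^2$. The cone structure gives
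$$\nabla^2\xi_i=0,\qquad\nabla^2h^2=2\Big(g_Y-\sum d\xi_i\otimes d\xi_i\Big).$$

\smallskip
There is $\sigma=\sigma(m,\kappa)\in(0,\kappa/4)$ such that for $r\le\sigma$, every ball $B_{r/2}(x)$ contains a point with $\rho\ge2\sigma r$. Indeed, otherwise some blow-up limit would have $\rho_\infty=0$ on $B_{1/2}(o)$, contrary to (L2). So for $r\le\sigma$ the {\it thick part}
$$T_r(x)=\{z\mid d(x,z)\le r,\ \rho(z)\ge\sigma r\}$$
contains a ball of radius $\sigma r$. We fix the exponents
$$a=1-\frac1m\ <\ b=1-\frac1{2m}\ <\ q=1-\frac1{3m}.$$

\begin{defi}
Let $r\le\sigma$. A function $v\in C^2(B_{2r}(x))$ is admissible at $(x,r)$ if
$$v\ge0,\qquad v(x)=0,\qquad\cF(\nabla^2v)\le\rho^{\,q-2}.$$
For $t\le r$ we then put $\mu(t)=\min_{T_t(x)}v$.
\end{defi}

The main work is to prove the following.

\begin{prop}\label{growth}
There is $C_1=C_1(m,\kappa)\ge\sigma^{-1}$ such that $\mu(r)\le C_1r^q$ whenever $r\le C_1^{-1}$ and $v$ is admissible at $(x,r)$.
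\end{prop}

We will argue by contradiction twice, in the same setting. A {\it blow-up sequence} consists of functions $v_j$, admissible at $(x_j,r_j)$ in manifolds $M_j\in\cM(m,\kappa)$, such that $r_j\to0$ and $\epsilon_j=r_j^q/\mu_j(r_j)\to0$. We multiply the metrics by $r_j^{-2}$, divide $v_j$ by $\mu_j(r_j)$, and pass to a limit $(Y,o)$ as above. Then on $B_2(x_j)$,
\begin{equation}\label{eq:blow}
v_j\ge0,\qquad\cF(\nabla^2v_j)\le\epsilon_j\,\rho_j^{\,q-2}.
\end{equation}
Define a lower semi-continuous function $\vv:B_2(o)\to[0,\infty]$ by
$$\vv(z)=\inf\{\liminf v_j(z_j)\mid z_j\to z\}.$$
We have $v_j\ge1$ on a ball of radius $\sigma$ inside the thick part. We pass to a subsequence along which these balls converge. Then $\vv\ge1$ on a non-empty open subset of $\cR\cap B_1(o)$.

\begin{lem}\label{regular}
For any blow-up sequence, the following hold.

\smallskip\noindent
1) If $\phi$ is $C^2$ near $z\in\cR\cap B_2(o)$ and $\vv-\phi$ has a finite local minimum at $z$, then $\cF(\nabla^2\phi)(z)\le0$.

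\smallskip\noindent
2) $\vv>0$ on $\cR\cap B_2(o)$.
\end{lem}

\begin{proof}
1) Changing $\phi$ by a quartic term, we may assume that the minimum is strict. Along a subsequence, $v_j\circ\Phi_j-\phi$ then has local minima at points tending to $z$. At these points the Hessian of $\phi$ with respect to the pulled-back metric is at most that of $v_j\circ\Phi_j$. We conclude by \eqref{eq:blow} and the convergence of the Christoffel symbols.

2) This is Hopf's argument. The set $\cR\cap B_2(o)$ is connected, and $\vv$ does not vanish identically on it. If $\vv$ has a zero there, we can find a coordinate ball $\{|y|<R\}$, relatively compact in a chart, on which $\vv>0$ and whose boundary contains a zero $z$ of $\vv$. Put $\phi=c(e^{-K|y|^2}-e^{-KR^2})$. Since $\cF(\zeta\otimes\zeta)\ge|\zeta|^2$ for every covector $\zeta$, we have $\cF(\nabla^2\phi)>0$ on $\{R/2\le|y|\le R\}$ when $K$ is large. For small $c>0$, we have $\vv\ge\phi$ on the boundary of this annulus. By 1), the same holds inside it. Since $\phi\le0$ for $|y|\ge R$, the function $\vv-\phi$ has a local minimum at $z$. This contradicts 1).
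\end{proof}

It follows that passing from one scale to the next costs at most a fixed factor.

\begin{lem}\label{onestep}
There is $A=A(m,\kappa)\ge1$ such that if $r\le A^{-1}$ and $v$ is admissible at $(x,r)$, then
$$\mu(r)\le A\big(\mu(r/2)+r^q\big).$$
\end{lem}

\begin{proof}
Otherwise there is a blow-up sequence with $\mu_j(r_j/2)/\mu_j(r_j)\to0$. The points realizing $\mu_j(r_j/2)$ accumulate at a zero of $\vv$ in $\cR\cap B_1(o)$. This contradicts Lemma \ref{regular}.
\end{proof}

At nearly conical scales we need a much better inequality. For this we must compare $\vv$ with test functions at singular points too. The test functions will be built by the following Whitney type smoothing. Its statement is invariant under rescaling, so it also applies with $\rho_j$ in place of $\rho$.

\begin{lem}\label{whitney}
Let $f$ be a $\Lambda$-Lipschitz function on $M$, and let $\tau>0$. There is a smooth function $f^\tau$ such that, with $C=C(m)$,
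$$|f^\tau-f|\le\Lambda\min(\rho,\tau),\qquad|\nabla f^\tau|\le C\Lambda,\qquad|\nabla^2f^\tau|\le\frac{C\Lambda}{\min(\rho,\tau)} .$$
\end{lem}

\begin{proof}
Put $\ell=\min(\rho,\tau)/100$, and take a maximal disjoint family of balls $B_{\ell(y_i)}(y_i)$. The balls with three times these radii cover $M$. Those with twelve times these radii have bounded overlap. Using the harmonic charts, we get a partition of unity $\chi_i$ subordinate to the latter balls, with $\ell|\nabla\chi_i|+\ell^2|\nabla^2\chi_i|\le C$. Set $f^\tau=\sum f(y_i)\chi_i$. The estimates at a point $y$ follow from $f^\tau-f(y)=\sum(f(y_i)-f(y))\chi_i$.
\end{proof}

For $\theta\in\RR$, consider the statement

\smallskip\noindent
$(P_\theta)$: {\it There is $C_\theta$ such that $\mu(r)\le C_\theta r^q$ whenever $M\in\cM(m,\kappa)$, $r\le C_\theta^{-1}$, $\Theta(x,r)\ge\theta$ and $v$ is admissible at $(x,r)$.}

\smallskip\noindent
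It holds for $\theta=1-\kappa$, because then $x\in T_r(x)$ by c), and so $\mu(r)=0$. Let
$$\theta_*=\inf\{\theta\ge0\mid(P_\theta)\text{ holds}\}.$$
Thus $(P_\theta)$ holds for all $\theta>\theta_*$. This allows us to move a minimum from a point of density larger than $\theta_*$ into the regular set.

\begin{lem}\label{move}
Consider a blow-up sequence and a point $z\in B_2(o)$ with $\Theta(z)>\theta_*$. Suppose that, along a subsequence, we have points $z_j\to z$ and $C^2$ functions $\phi_j$ on balls of a fixed radius about $z_j$ such that:

\smallskip\noindent
1) $\phi_j$ converges uniformly to a continuous function $\phi$;

\smallskip\noindent
2) $\cF(\nabla^2\phi_j)\ge-\epsilon_j'\,\rho_j^{\,q-2}$, where $0\le\epsilon_j'\to0$;

\smallskip\noindent
3) on these balls $v_j-\phi_j$ is minimal at $z_j$, and $(v_j-\phi_j)(z_j)\to\beta\in\RR$.

\smallskip\noindent
Then every neighborhood of $z$ contains a point $z'\in\cR$ with $(\vv-\phi)(z')\le\beta$.
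\end{lem}

\begin{proof}
Fix $\theta\in(\theta_*,\Theta(z))$ and a small $t>0$. By volume convergence, $\Theta(z_j,tr_j)\ge\theta$ in the original metric for large $j$. By superadditivity and \eqref{eq:blow},
$$\cF(\nabla^2(v_j-\phi_j))\le\cF(\nabla^2v_j)-\cF(\nabla^2\phi_j)\le(\epsilon_j+\epsilon_j')\,\rho_j^{\,q-2}.$$
So in the original metric, the function
$$\frac{r_j^q}{\epsilon_j+\epsilon_j'}\Big(v_j-\phi_j-(v_j-\phi_j)(z_j)\Big)$$
is admissible at $(z_j,tr_j)$. We apply $(P_\theta)$ and return to the rescaled metric. This gives points $z_j'$ with $d(z_j,z_j')\le t$, $\rho_j(z_j')\ge\sigma t$ and
$$(v_j-\phi_j)(z_j')\le(v_j-\phi_j)(z_j)+C_\theta\,t^q(\epsilon_j+\epsilon_j').$$
Take $z'$ to be a limit point of the $z'_j$.
\end{proof}

\begin{lem}\label{positive}
For any blow-up sequence, $\vv(z)>0$ at every $z\in B_2(o)$ with $\Theta(z)>\theta_*$.
\end{lem}

\begin{proof}
Suppose that $\vv(z)=0$. Then $z\notin\cR$ by Lemma \ref{regular}. Along a subsequence, choose $y_j\to z$ and $\tau_j\in(0,1)$ with $\tau_j\to0$ and $v_j(y_j)\le\tau_j^3$. Let $\zeta_j$ be the smoothing of $d(y_j,\cdot)$ given by Lemma \ref{whitney} with parameter $\tau_j$, and put $\phi_j=-\tau_j^2\zeta_j$.

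On a closed ball of small fixed radius about $y_j$ we have $\rho_j\le1$. There $\phi_j\to0$ uniformly, and
$$|\nabla^2\phi_j|\le\frac{C\tau_j^2}{\min(\rho_j,\tau_j)}\le C\tau_j\,\rho_j^{\,q-2}.$$
Let $z_j$ minimize $v_j-\phi_j$ on this ball. Comparing with the value at $y_j$, we get $\zeta_j(z_j)\le2\tau_j$. So $z_j\to z$, and the minimum tends to $0$. Lemma \ref{move} now gives a zero of $\vv$ in $\cR\cap B_2(o)$, contrary to Lemma \ref{regular}.
\end{proof}

The next lemma is where codimension two enters. It gives a lower bound for $\vv$ with an exponent strictly less than $1$.

\begin{lem}\label{cone}
Suppose that the limit of a blow-up sequence is a cone $Y=\RR^k\times C$ as in {\rm(L3)}, with $\theta_*\le\Theta(o)<1$. Then there are $c,h_0>0$ such that
$$\vv\ \ge\ c\,(h^a-|\xi|^2)\qquad\text{on }\{|\xi|<1,\ 0<h<h_0\}.$$
\end{lem}

\begin{proof}
The spine consists of singular points, so $k\le m-2$ by (L2). By (L4), the eigenvalues of $a^{-1}h^{2-a}\nabla^2h^a$ on $\cR$ are $a-1$, $1$ and $0$, with multiplicities $1$, $m-k-1$ and $k$. Hence
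$$\cF(\nabla^2h^a)=a\,h^{a-2}\big((m-1)(a-1)+m-k-1\big)\ \ge\ \frac am\,h^{a-2}.$$
Also $\cF(-\nabla^2|\xi|^2)\ge-4m$. We choose $h_0<1/2$ such that $\cF(\nabla^2(h^a-|\xi|^2))\ge1$ on $\cR\cap\{h<2h_0\}$. By (L3), Lemma \ref{positive} and lower semi-continuity, $\vv\ge c$ on the compact set $\{|\xi|\le1,\ h=h_0\}$ for some $c>0$. For $h_1\in(0,h_0)$, put
$$U=\{|\xi|<1,\ h_1<h<h_0\},\qquad\phi=c\,(h^a-|\xi|^2-h_1^a).$$
Then $\vv\ge\phi$ on $\partial U$. It suffices to prove that $\vv\ge\phi$ on $U$, since we can then let $h_1\to0$.

We first transfer $\phi$ to $M_j$. We work on a small fixed neighborhood of $\overline U$ and on the corresponding regions of $M_j$. There $\phi$ is Lipschitz, and on the regular part it has bounded Hessian and satisfies $\cF(\nabla^2\phi)\ge c$. Choose uniformly Lipschitz functions $f_j$ on $M_j$ which converge uniformly to $\phi$ on this neighborhood. Fix $\tau\in(0,1)$. Composing the smoothing $\rho_j^\tau$ with a cut-off function on $\RR$, we get $\chi:M_j\to[0,1]$ with
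$$\chi=0\ \text{ on }\{\rho_j\le\tau\},\qquad\chi=1\ \text{ on }\{\rho_j\ge4\tau\},\qquad\tau|\nabla\chi|+\tau^2|\nabla^2\chi|\le C .$$
For large $j$, define
$$\phi_{j,\tau}=\chi\cdot(\phi\circ\Phi_j^{-1})+(1-\chi)\,f_j^\tau .$$
In what follows, $C$ does not depend on $\tau$, and $j$ is large depending on $\tau$. On $\{\rho_j\ge\tau\}$, the two functions being glued differ by at most $C\tau$, and their gradients are bounded by $C$. Hence $|\phi_{j,\tau}-f_j|\le C\tau$ everywhere, and
$$|\nabla^2\phi_{j,\tau}|\le\frac C{\rho_j}\le C\tau^{1-q}\,\rho_j^{\,q-2}\qquad\text{on }\{\rho_j\le4\tau\}.$$
On $\{\rho_j>4\tau\}$ we have $\cF(\nabla^2\phi_{j,\tau})\ge0$ by (L1). Letting $\tau=\tau_j$ tend to $0$ slowly enough, we obtain functions $\phi_j$ which satisfy 1) and 2) of Lemma \ref{move}.

Now suppose that $\beta=\min_{\overline U}(\vv-\phi)<0$. This minimum is attained only in $U$. Realize the convergence in a common metric space. Let $K_j\subset M_j$ be the set of points within distance $\eta_j$ of $\overline U$, where $\eta_j\to0$ slowly. Let $z_j$ minimize $v_j-\phi_j$ on $K_j$. Along a subsequence, the minima tend to $\beta$ and $z_j$ tends to a point $z\in U$. For large $j$, the set $K_j$ contains a ball of fixed radius about $z_j$. By (L3), $\Theta(z)>\theta_*$. So Lemma \ref{move} shows that the minimum $\beta$ is also attained at a point of $U\cap\cR$. Since $\cF(\nabla^2\phi)>0$ at that point, this contradicts Lemma \ref{regular}.
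\end{proof}

\begin{lem}\label{good}
There is an integer $Q=Q(m,\kappa)\ge1$ with the following property. Suppose that $r\le1/Q$, that $v$ is admissible at $(x,r)$, and that
\begin{equation}\label{eq:good}
\Theta(x,r)\ge\theta_*-\frac1Q,\qquad\Theta(x,2^{-Q}r)-\Theta(x,2^Qr)\le\frac1Q .
\end{equation}
Then for some $l\in\{1,\dots,Q\}$,
$$\mu(r)\le2^{lb}\,\mu(2^{-l}r)+Qr^q .$$
\end{lem}

\begin{proof}
Otherwise, taking $Q=j$, we get a blow-up sequence with
$$\mu_j(2^{-l}r_j)\le2^{-lb}\mu_j(r_j)\qquad\text{for }1\le l\le j .$$
By \eqref{eq:good} and (L3), the limit $Y$ is a cone with vertex $o$, and $\Theta(o)\ge\theta_*$. If $\Theta(o)=1$, then c) gives $x_j\in T_{r_j}(x_j)$ for large $j$. Then $\mu_j(r_j)=0$, which is impossible. So Lemma \ref{cone} applies.

For each $l$, the points realizing $\mu_j(2^{-l}r_j)$ accumulate at a point $z_l\in Y$ with
$$d(o,z_l)\le2^{-l},\qquad\rho_\infty(z_l)\ge\sigma2^{-l},\qquad\vv(z_l)\le2^{-lb}.$$
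Since $\rho_\infty$ is $1$-Lipschitz and vanishes on the spine, $h(z_l)\ge\sigma2^{-l}$. Thus for all large $l$,
$$2^{-lb}\ \ge\ c\,\big(\sigma^a2^{-la}-4^{-l}\big).$$
This is impossible because $a<b<2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
We show that $(P_{\theta_*-1/Q})$ holds. By the definition of $\theta_*$, this implies $(P_0)$, which is the proposition.

Let $r\le\min(\sigma,A^{-1},Q^{-1})$, let $\Theta(x,r)\ge\theta_*-1/Q$, and let $v$ be admissible at $(x,r)$. At every scale $2^{-i}r$, $i\ge0$, the function $v$ is admissible and the first condition in \eqref{eq:good} holds. Call $i$ {\it good} if the second condition also holds at this scale, and {\it bad} otherwise. Since $\Theta$ is monotone and takes values in $(0,1]$,
$$\sum_{i\ge0}\big(\Theta(x,2^{-i-Q}r)-\Theta(x,2^{-i+Q}r)\big)\le2Q .$$
So there are at most $2Q^2$ bad indices. Put $\gamma_i=2^{ib}r^{-q}\mu(2^{-i}r)$. Lemmas \ref{good} and \ref{onestep} give
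\begin{align*}
\gamma_i&\le\gamma_{i+l}+Q\,2^{-i(q-b)}\quad\text{for some }l\ge1,&&\text{if $i$ is good},\\
\gamma_i&\le A\big(\gamma_{i+1}+2^{-i(q-b)}\big),&&\text{if $i$ is bad}.
\end{align*}
Moreover $\gamma_i\to0$, because $v$ is Lipschitz near $x$, $v(x)=0$ and $b<1$. Starting from $i=0$ and iterating, we obtain
$$r^{-q}\mu(r)=\gamma_0\le A^{2Q^2}Q\sum_{i\ge0}2^{-i(q-b)} .$$
The sum converges because $b<q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
We replace $\cF$ by the smooth concave function
$$G(B)=-\log\tr e^{-P(B)},\qquad\cF-\log m\le G\le\cF .$$
Its derivative is $(m-2)W+I$, where $W=e^{-P(B)}/\tr e^{-P(B)}$, so $G$ is uniformly elliptic. Also, $G(B)$ is the infimum of $\tr(WP(B))+\tr(W\log W)$ over positive matrices $W$ of trace one. Thus in a local orthonormal frame, $G(\nabla^2\cdot)$ is a Bellman operator with smooth coefficients.

Choose a smooth function $f$ with $\frac1{2\rho}\le f\le\frac1\rho$. The equation
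\begin{equation}\label{eq:bellman}
G(\nabla^2w)-w=f
\end{equation}
has a smooth solution on $M$, by the continuity method with right-hand side $tf$. Indeed, $w=-\log m$ is a solution for $t=0$, and the linearization is always invertible. The maximum principle and the Evans--Krylov theory \cite[Chapter 17]{GT} give a priori estimates. These depend on $(M,g)$, but we use them only for existence.

At a maximum of $w$ we have $G(\nabla^2w)\le G(0)=-\log m$. Hence $w\le-\log m$ everywhere. Since $\rho\le1$, we get
\begin{equation}\label{eq:super}
\cF(\nabla^2w)\le f+w+\log m\le\rho^{-1}\le\rho^{\,q-2}.
\end{equation}
Let $w$ attain its minimum at $x$, and put $v=w-w(x)$ and $r=C_1^{-1}$. By \eqref{eq:super}, $v$ is admissible at $(x,r)$. Proposition \ref{growth} gives a point $z$ with $\rho(z)\ge\sigma r$ and $v(z)\le C_1$.

In the harmonic chart at $z$, choose a smooth function $\zeta$ supported in $B_{\sigma r/2}(z)$ with
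$$0\le\zeta\le\zeta(z)=C_1+1,\qquad|\nabla^2\zeta|\le C(m,\kappa).$$
Then $v-\zeta$ has a negative minimum at a point $z'\in B_{\sigma r/2}(z)$. At $z'$ we have $\nabla^2w\ge\nabla^2\zeta$, $v\le C_1+1$ and $f\le2/(\sigma r)$. So the first inequality in \eqref{eq:super} gives
$$-C(m,\kappa)\le\frac2{\sigma r}+w(x)+C_1+1+\log m .$$
Thus $w\ge-L$ with $L=L(m,\kappa)$. Finally, by \eqref{eq:bellman},
$$\cF(\nabla^2w)\ge G(\nabla^2w)=f+w\ge\frac1{2\rho}-L .$$
\end{proof}

\section{Existence of Ricci positive metrics}

We first turn the function of Theorem \ref{barrier} into a conformal factor.

\begin{prop}\label{conformal}
There is $C_2=C_2(m,\kappa)$ such that for every $(M,g)\in\cM(m,\kappa)$ and every $\eta\in(0,C_2^{-1}]$, there is a smooth function $u$ with $0\le u\le C_2\eta$ and
$$\Ric(e^{2u}g)\ \ge\ \Ric(g)+\eta\Big(\frac1\rho-C_2\Big)g .$$
\end{prop}

\begin{proof}
Let $w$ and $L$ be as in Theorem \ref{barrier}, and put
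$$C_2=4mL,\qquad W=1-4m\eta w,\qquad u=\frac1m\log W .$$
Then $1\le W\le2$, $0\le u\le4L\eta$ and
$$\nabla^2u=-\frac{4\eta}W\,\nabla^2w-m\,du\otimes du .$$
The formula for a conformal change is
$$\Ric(e^{2u}g)=\Ric(g)-P(\nabla^2u)+(m-2)\big(du\otimes du-|du|^2g\big).$$
Since $P(du\otimes du)\ge|du|^2g$, the gradient terms have a non-negative sum. Therefore
$$\Ric(e^{2u}g)\ge\Ric(g)+\frac{4\eta}W\Big(\frac1{2\rho}-L\Big)g\ge\Ric(g)+\eta\Big(\frac1\rho-4L\Big)g .$$
\end{proof}

We can now prove the two main theorems.

\begin{proof}[Proof of Theorem \ref{main2}]
Fix a small $\epsilon>0$. Let $\omega_\delta$, $\delta\le\delta_0$, be the family given by Theorem \ref{smoothing}, with Riemannian metrics $g_\delta$. By that theorem and Lemma \ref{epsreg}, all $(X,g_\delta)$ belong to one class $\cM(2n,\kappa)$. Here $\kappa$ depends on $\epsilon$ but not on $\delta$. We choose the remaining parameters in the following order:
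$$\eta=\frac\epsilon{C_2(2n,\kappa)},\qquad\tau=\frac\eta{C_0},\qquad\delta=\min(\delta_0,\epsilon c_\tau),$$
where $c_\tau$ is given by Lemma \ref{thick}. Where $\rho\ge\tau$, we have $\delta/(S+\delta)\le\epsilon$. Where $\rho<\tau$, we have $\eta/\rho\ge C_0$. So on all of $X$,
$$C_0\,\frac\delta{S+\delta}\ \le\ C_0\,\epsilon+\frac\eta\rho .$$
Let $u$ be given by Proposition \ref{conformal}. Then $0\le u\le\epsilon$, and Theorem \ref{smoothing} iii) gives
$$\Ric(e^{2u}g_\delta)\ \ge\ \big(\lambda-(2C_0+1)\epsilon\big)g_\delta\ \ge\ (\lambda-C\epsilon)\,e^{2u}g_\delta ,$$
with $C$ independent of $\epsilon$.

Now take $\epsilon=\epsilon_j\to0$ with $C\epsilon_j\le1/j$. By i) and iii) of Theorem \ref{smoothing}, the resulting K\"ahler metrics $\omega_j$ form a regularization of $\omega$. If $\lambda\ne0$, we discard finitely many terms and multiply $\tilde g_j$ by the positive constant $(\lambda-1/j)/\lambda$, which tends to $1$. This gives $\Ric(\tilde g_j)\ge\lambda\tilde g_j$. Since $u_j\to0$ uniformly, the distance functions of $\tilde g_j$ and of $g_j$ have the same uniform limit $d_\omega$.
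\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $(X,D)$ be klt with $-(K_X+D)$ ample, and let $\omega_0$ be any K\"ahler form. Choose a K\"ahler form $\beta\in2\pi c_1(-(K_X+D))$, and write
$$\beta+2\pi[D]=\Ric(\omega_0)+\ddb\psi .$$
By the klt condition, $e^{-\psi}\in L^p$ for some $p>1$. The $\alpha$-invariant of $[\omega_0]$ is positive \cite{Ti87}. So by H\"older's inequality, for small $\lambda>0$,
$$\int_Xe^{-\lambda\phi-\psi}\,\omega_0^n\le C\qquad\text{for all $\omega_0$-psh $\phi$ with }\sup\phi=0 .$$
We may also assume that $\lambda\omega_0\le\beta$. The functional in (V2), with $t=\lambda$ and $f=e^{-\psi}$, is then coercive. Hence there is a bounded solution of
$$(\omega_0+\ddb\varphi)^n=e^{-\lambda\varphi-\psi}\,\omega_0^n .$$
Since $\Ric(\omega_0)-\lambda\omega_0+\ddb\psi=\beta-\lambda\omega_0+2\pi[D]\ge0$, this solution defines a singular K\"ahler metric $\omega$ with $\Ric(\omega)\ge\lambda\omega$. Theorem \ref{main2} now gives a smooth metric $\tilde g$, conformal to a K\"ahler metric in $[\omega_0]$, with $\Ric(\tilde g)\ge\lambda\tilde g>0$.
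\end{proof}

Finally, the case $\lambda=0$ shows that the ${\rm RCD}(0,2n)$ spaces of \cite[Theorem 1.3]{GSS} are non-collapsed limits of manifolds with almost non-negative Ricci curvature.

\begin{cor}
Let $X$ be a compact K\"ahler manifold. Suppose that $\Ric(\omega_0)+\ddb\psi\ge0$ for a quasi-psh function $\psi$ with $e^{-\psi}$ integrable. Then $X$ has Riemannian metrics $\tilde g_j$ with $\Ric(\tilde g_j)\ge-\frac1j\tilde g_j$, uniformly bounded diameter, and volume bounded below by a positive constant.
\end{cor}

\begin{proof}
Add a constant to $\psi$ so that $\int_Xe^{-\psi}\omega_0^n=V$. By \cite{Bo2,Ko}, the equation $(\omega_0+\ddb\varphi)^n=e^{-\psi}\omega_0^n$ has a bounded solution. Apply Theorem \ref{main2} with $\lambda=0$.
\end{proof}

\begin{thebibliography}{BBEGZ}

\bibitem[An]{An} Anderson, M. T.: Convergence and rigidity of manifolds under Ricci curvature bounds. Invent. Math., 102 (1990), 429--445.

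\bibitem[Au]{Au} Aubin, T.: M\'etriques riemanniennes et courbure. J. Diff. Geom., 4 (1970), 383--424.

\bibitem[BM]{BM} Bazaikin, Ya. V. and Matvienko, I. V.: On the moment-angle manifolds with positive Ricci curvature. arXiv:1011.5371.

\bibitem[Be]{Be} Berman, R.: A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics. Adv. Math., 248 (2013), 1254--1297.

\bibitem[BBEGZ]{BBEGZ} Berman, R.; Boucksom, S.; Eyssidieux, P.; Guedj, V. and Zeriahi, A.: K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties. J. Reine Angew. Math., 751 (2019), 27--89.

\bibitem[BBGZ]{BBGZ} Berman, R.; Boucksom, S.; Guedj, V. and Zeriahi, A.: A variational approach to complex Monge--Amp\`ere equations. Publ. Math. IH\'ES, 117 (2013), 179--245.

\bibitem[Bo1]{Bo1} Berndtsson, B.: A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry. Invent. Math., 200 (2015), 149--200.

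\bibitem[Bo2]{Bo2} Berndtsson, B.: The openness conjecture and complex Brunn--Minkowski inequalities. Complex geometry and dynamics, Abel Symp., 10, Springer, 2015, 29--44.

\bibitem[dBS]{dBS} de Borbon, M. and Spotti, C.: SNC K\"ahler--Einstein metrics and RCD spaces. arXiv:2601.18741.

\bibitem[Cab]{Cab} Cabr\'e, X.: Nondivergent elliptic equations on manifolds with nonnegative curvature. Comm. Pure Appl. Math., 50 (1997), 623--665.

\bibitem[Cao]{Cao} Cao, J.: Ohsawa--Takegoshi extension theorem for compact K\"ahler manifolds and applications. Complex and symplectic geometry, Springer INdAM Ser., 21, 2017, 19--38.

\bibitem[CC0]{CC0} Cheeger, J. and Colding, T. H.: Lower bounds on Ricci curvature and the almost rigidity of warped products. Ann. of Math., 144 (1996), 189--237.

\bibitem[CC1]{CC1} Cheeger, J. and Colding, T. H.: On the structure of spaces with Ricci curvature bounded below. I. J. Diff. Geom., 46 (1997), 406--480.

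\bibitem[CC2]{CC2} Cheeger, J. and Colding, T. H.: On the structure of spaces with Ricci curvature bounded below. II. J. Diff. Geom., 54 (2000), 13--35.

\bibitem[CN]{CN} Cheeger, J. and Naber, A.: Lower bounds on Ricci curvature and quantitative behavior of singular sets. Invent. Math., 191 (2013), 321--339.

\bibitem[CDS]{CDS} Chen, X. X.; Donaldson, S. and Sun, S.: K\"ahler--Einstein metrics on Fano manifolds. I: Approximation of metrics with cone singularities. J. Amer. Math. Soc., 28 (2015), 183--197.

\bibitem[Co]{Co} Colding, T. H.: Ricci curvature and volume convergence. Ann. of Math., 145 (1997), 477--501.

\bibitem[Da]{Da} Datar, V.: On convexity of the regular set of conical K\"ahler--Einstein metrics. Math. Res. Lett., 23 (2016), 105--126.

\bibitem[De]{De} Demailly, J.-P.: Regularization of closed positive currents and intersection theory. J. Algebraic Geom., 1 (1992), 361--409.

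\bibitem[Di]{Di} Ding, W. Y.: Remarks on the existence problem of positive K\"ahler--Einstein metrics. Math. Ann., 282 (1988), 463--471.

\bibitem[Eh]{Eh} Ehrlich, P.: Metric deformations of curvature. I. Local convex deformations. Geom. Dedicata, 5 (1976), 1--23.

\bibitem[GT]{GT} Gilbarg, D. and Trudinger, N. S.: Elliptic partial differential equations of second order. Second edition, Springer, 1983.

\bibitem[GW]{GW} Guan, P. and Wang, G.: Conformal deformations of the smallest eigenvalue of the Ricci tensor. Amer. J. Math., 129 (2007), 499--526.

\bibitem[GSS]{GSS} Guo, B.; Song, J. and Sturm, J.: Geometric stability for complex Monge--Amp\`ere equations. arXiv:2609.28978.

\bibitem[JMR]{JMR} Jeffres, T.; Mazzeo, R. and Rubinstein, Y.: K\"ahler--Einstein metrics with edge singularities. Ann. of Math., 183 (2016), 95--176.

\bibitem[Ko]{Ko} Ko\l odziej, S.: The complex Monge--Amp\`ere equation. Acta Math., 180 (1998), 69--117.

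\bibitem[Li]{Li} Li, Y.: On collapsing Calabi--Yau fibrations. J. Diff. Geom., 117 (2021), 451--483.

\bibitem[Re]{Re} Reiser, P.: Positive Ricci curvature on twisted suspensions. arXiv:2401.06587.

\bibitem[SY]{SY} Sha, J.-P. and Yang, D.: Positive Ricci curvature on compact simply connected $4$-manifolds. Proc. Sympos. Pure Math., 54, Part 3 (1993), 529--538.

\bibitem[Sh]{Sh} Shen, L. M.: Smooth approximation of conic K\"ahler metric with lower Ricci curvature bound. Pacific J. Math., 284 (2016), 455--474.

\bibitem[ST]{ST} Sz\'ekelyhidi, G. and Tosatti, V.: Regularity of weak solutions of a complex Monge--Amp\`ere equation. Anal. PDE, 4 (2011), 369--378.

\bibitem[Ti87]{Ti87} Tian, G.: On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$. Invent. Math., 89 (1987), 225--246.

\bibitem[Ti15]{Ti15} Tian, G.: K-stability and K\"ahler--Einstein metrics. Comm. Pure Appl. Math., 68 (2015), 1085--1156.

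\bibitem[TW]{TW} Tian, G. and Wang, F.: On the existence of conic K\"ahler--Einstein metrics. Adv. Math., 375 (2020), 107413.

\bibitem[WZ]{WZ} Wang, Y. and Zhang, X.: Measure estimates, Harnack inequalities and Ricci lower bound. arXiv:1102.5567.

\bibitem[Y]{Y} Yau, S.-T.: On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I. Comm. Pure Appl. Math., 31 (1978), 339--411.

\bibitem[ZZ]{ZZ} Zhou, X. and Zhu, L.: Siu's lemma, optimal $L^2$ extension and applications to twisted pluricanonical sheaves. Math. Ann., 377 (2020), 675--722.

\end{thebibliography}
\end{document}
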